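\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hZ}{\widehat Z}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\R}{\mathbb R}

\title[Free groups with full limit sets]{Finitely generated free groups with full limit sets in quaternionic and octonionic hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be the octonionic hyperbolic plane, or a quaternionic or complex hyperbolic space of dimension \(n\geq5\). We construct a discrete free group of finite rank of isometries of \(X\) whose limit set is all of \(\partial X\). Thus the Kazhdan groups \(F_4^{-20}\) and \(\mathrm{Sp}(n,1)\), \(n\geq5\), contain finitely generated discrete subgroups with full limit set that are not lattices. This settles cases recorded as open by Dey and Hurtado.
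\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

About fifty years ago, J\o rgensen \cite{Jor} found hyperbolic \(3\)-manifolds that fiber over the circle. Their fiber groups have a remarkable property: they are finitely generated and have infinite covolume, yet their orbits accumulate at every point of the sphere at infinity.

We recall the terminology. Let \(X\) be a rank-one symmetric space of noncompact type and \(\Gamma\) a discrete group of isometries of \(X\). The \emph{limit set} \(\Lambda(\Gamma)\) is the accumulation set of an orbit in \(\partial X\). It is \emph{full} if it equals \(\partial X\). Lattices have full limit set, and one may ask for a converse.

\begin{question}\label{ques:full}
Must a finitely generated discrete subgroup of \(\operatorname{Isom}(X)\) with full limit set be a lattice?
\end{question}

The answer is yes for the real hyperbolic plane. It is no for the other real and complex hyperbolic spaces, where some lattices map onto \(\mathbb Z\) with finitely generated kernel \cite{Kielak,Stover}. Property (T) rules out such maps for the remaining spaces. Dey and Hurtado constructed infinitely generated examples in every noncompact semisimple group. They point out that no finitely generated example is known in \(\mathrm{Sp}(n,1)\), \(n\geq2\), or in \(F_4^{-20}\) \cite[Remark~1.5]{DH}. We prove the following.

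\begin{thm}\label{thm:main}
Let \(X\) be \(\mathbf H^2_{\mathbb O}\), or \(\mathbf H^n_{\mathbb H}\) or \(\mathbf H^n_{\mathbb C}\) with \(n\geq5\). Then \(\operatorname{Isom}(X)\) contains a discrete free subgroup of finite rank whose limit set is \(\partial X\).
\end{thm}

Lattices in these groups are not free, so Question~\ref{ques:full} has a negative answer. By Corlette's gap theorem \cite{Corlette}, the quaternionic and octonionic examples have critical exponent at most \(4n\) and \(16\), although their limit sets have Hausdorff dimension \(4n+2\) and \(22\).

The proof uses a totally geodesic copy \(Y\) of \(\mathbf H^5_{\R}\) in \(X\). We take it inside \(\mathbf H^n_{\R}\), or inside an octonionic line \(\mathbf H^8_{\R}\). The proof also applies to \(X=\mathbf H^n_{\R}\), \(n\geq5\). It does not reach three quaternionic spaces.

\begin{conjecture}
Theorem~\ref{thm:main} holds for \(\mathbf H^n_{\mathbb H}\) with \(n=2,3,4\).
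\end{conjecture}

Put \(G=\operatorname{Isom}(X)^\circ\), and let \(L<G\) be the connected subgroup with Lie algebra \(\mathfrak{so}(5,1)\) that corresponds to \(Y\). Fix a point \(\xi_*\in\partial Y\), let \(N<G\) be its horospherical subgroup, and put \(U=N\cap L\). Fix \(r_1,\dots,r_\nu\in N\) commuting with \(U\). Theorem~\ref{thm:main} will follow from the next two propositions.

\begin{prop}\label{prop:construction}
There are a free subgroup \(\Gamma<L\) of rank \(13\) and elements \(g_1,\dots,g_\nu\in L\) such that:
\begin{itemize}
\item \(\Lambda(\Gamma)=\partial Y\), and some loxodromic element of \(\Gamma\) fixes \(\xi_*\);
\item \(\Gamma\) and the elements \(c_i=r_ig_i\) generate a discrete free group \(\hG\) of rank \(13+\nu\).
\end{itemize}
\end{prop}

\begin{prop}\label{prop:spread}
If \(L\) and \(r_1,\dots,r_\nu\) generate \(G\) as a semigroup, then every such group \(\hG\) has limit set \(\partial X\).
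\end{prop}

Most of the work goes into Proposition~\ref{prop:construction}. The group \(\Gamma\) is a limit of geometrically finite groups. At each step we enlarge the group by a tower of octahedral blocks, slightly bent in \(Y\). The bending makes certain cusps curl back almost onto themselves. Blocks that are far apart in the tower then line up in \(Y\) as a thin chain, which can follow an arc to any prescribed open subset of \(\partial Y\). Dehn filling turns the enlarged group into a small perturbation of the original one.

Several ingredients are classical. The blocks are those of Agol \cite{Agol}. Their appearance in limits of high Dehn twists goes back to Bonahon--Otal \cite{BO} and Kerckhoff--Thurston \cite{KT}, and rests on J\o rgensen's limits of cyclic groups \cite{JM}. For bending see \cite{JoM}, for groups built along necklaces of spheres see \cite{GLT}, and for the ping-pong method see \cite{Maskit}. The filling theorem we use is due to Weisman \cite{Weisman}. Dey and Hurtado \cite{DH} also reach a countable dense set of targets one at a time, adding a generator for each. Here the number of generators stays fixed.

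\medskip
\noindent\textbf{Outline of the paper.}
Section~\ref{sec:prelim} introduces towers and shows how to fill and bend them. Section~\ref{sec:construction} builds the chain, realizes it in a tower, and proves discreteness. Section~\ref{sec:main} passes from \(\partial Y\) to \(\partial X\).

\section{Preliminaries}\label{sec:prelim}

\subsection{Rank-one geometry}

Scale \(X\) so that \(Y\) has curvature \(-1\), and fix \(o\in Y\). Every isometry of \(Y\) extends to \(X\). The group \(L\) is \(\mathrm{SO}(5,1)^\circ\), or \(\mathrm{Spin}(5,1)\) in the octonionic case. Let \(\iota\in L\) be the central element given by a full rotation. Nearest-point projection extends to a continuous \(L\)-equivariant map \(\pr\colon\overline X\to\overline Y\) of the compactifications, and \(\pr^{-1}(\xi)=\{\xi\}\) for \(\xi\in\partial Y\).

We use freely the stability of quasi-geodesics and their local-to-global principle \cite[Ch.~3]{CDP}, and also the following consequence.

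\begin{lemma}\label{lem:Q}
Consider a concatenation of uniform quasi-geodesics in \(X\). Suppose that at each break point the Gromov product of any earlier point with any later point is uniformly bounded. Suppose also that each unit ball contains boundedly many break points. Then the concatenation is a uniform quasi-geodesic.
\end{lemma}

\begin{proof}
Each subpath stays near the geodesic joining its ends, because its break points do. A subpath with ends at bounded distance therefore has boundedly many break points, and hence bounded length. An arbitrary subpath can be cut into such pieces, their number being linear in the distance between its ends.
\end{proof}

\begin{thm}[{Weisman \cite[Theorems~1.4, 1.10, 1.11]{Weisman}}]\label{thm:W}
Let \(\rho\) be a faithful geometrically finite representation of a group \(\Gamma\) in a rank-one simple Lie group. Suppose that \(\rho_i\to\rho\), and that \(\rho_i(P)\to\rho(P)\) in the Chabauty topology for each maximal parabolic subgroup \(P\). Then, for large \(i\):
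\begin{itemize}
\item \(\rho_i(\Gamma)\) is geometrically finite, and each of its parabolic elements lies in some \(\rho_i(P)\);
\item \(\rho_i\) has finite kernel on the quotient of \(\Gamma\) by the normal closure of the groups \(\ker(\rho_i|_P)\).
\end{itemize}
Moreover, \(\rho_i(\Gamma)\to\rho(\Gamma)\) in the Chabauty topology, and the limit sets converge in the Hausdorff topology.
\end{thm}

\subsection{Pants representations}

Let \(S\) be the oriented surface made of twelve pairs of pants
\[
P,\ P',\ D_1,\ D_2,\ D_1',\ D_2',\ E_1,\dots,E_6,
\]
glued along the cuffs
\begin{gather*}
p=PP',\quad k=PD_1,\quad k'=P'D_1',\quad s=D_1D_2,\quad s'=D_1'D_2',\\
a=PE_1,\quad b=P'E_2,\quad E_iE_j\ \text{ for } ij=12,13,24,35,36,45,46,56.
\end{gather*}
The six remaining cuffs are punctures, and \(\pi_1S\) is free of rank \(13\).

A \emph{pants representation} is a homomorphism \(\rho\colon\pi_1S\to L\) under which each pants group preserves a plane \(\Pi\subset Y\), acts on it as the thrice-punctured sphere group, and acts trivially on its normal space \(N(\Pi)\cong\R^3\) in \(Y\).

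The \emph{chart} at a cusp point \(y\) is the closed upper half-space model of \(\overline Y\) in which \(y=\infty\) and the cuff acts as a translation of length \(2\). Write \(|\cdot|_y\) for its Euclidean norm. Let \(h(y,y')\) be the diameter, in the chart at \(y\), of the height-one horoball at \(y'\). Then
\begin{equation}\label{eq:inv}
|\xi-y'|_y\,|\xi-y|_{y'}=h(y,y')\qquad(\xi\in\overline Y\setminus\{y,y'\}).
\end{equation}
Two such parabolics preserve a common \(\mathbf H^3_{\R}\). If they generate a discrete group, Shimizu's lemma \cite[II.C.5]{Maskit} therefore gives \(h(y,y')\leq4\).

In the chart of an interior cuff \(e\), the two adjacent planes \(\Pi,\Pi'\) stand over parallel lines. The \emph{offset} \(w_e\in N(\Pi)\) is the perpendicular vector from the line of \(\Pi'\) to the line of \(\Pi\). Identify \(N(\Pi)\) with \(N(\Pi')\) by \emph{minus} the Euclidean translation, so that the two offsets agree. After choosing an oriented frame \(e_1,e_2,e_3\) for each pair of pants, these identifications form an \(\mathrm{SO}(3)\)-\emph{connection} on the dual graph. The centralizer of a cuff acts as \(\R\times\operatorname{Isom}^+(\R^3)\). Hence the connection, the offsets and the shears along the cuffs can be prescribed freely.

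We use the connection that is trivial except on \(E_3E_5\) and \(E_3E_6\). There it is given by rotations \(\omega_1,\omega_2\) that generate a free group and lie within \(\theta_0\) of the identity. The constants \(\theta_0\ll\alpha\ll1\ll d_0\) depend only on \(X\) and are fixed after Lemma~\ref{lem:bend}.

\subsection{Flips and towers}

Color the faces of a regular ideal octahedron alternately white and shaded, and double it along the white faces. The result is a \emph{block}. It is the product of a four-holed sphere with an interval, with a curve removed from the bottom and a curve crossing it twice removed from the top \cite{Agol}. Its boundary consists of four totally geodesic pairs of pants.

Consider the tiling of \(\mathbf H^3_{\R}\) by these octahedra, in the chart at a vertex \(y\). The octahedra at \(y\) stand over unit squares, and the vertices opposite to \(y\) are the centers of the squares, with \(h=1/2\). All other octahedra lie below height \(1/2\). A block accounts for one row of squares, parallel to the cuff, and its white faces at \(y\) are perpendicular to the cuff.

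Let \(e\) be a cuff between two different pairs of pants, with \(w_e\ne0\), and put \(u=w_e/|w_e|\). In the chart of \(e\), let \(t\) be the translation by \(w_e+u\), followed by a shift along the cuff that aligns the cusp points of \(\Pi\) and \(t\Pi'\). We lift \(t\) to \(L\) as \(\iota\) times a unipotent element. The planes \(\Pi\) and \(t\Pi'\) are bottom planes of a block. Twisting \(\rho\) by \(t\) along \(e\) gives a pants representation for a new decomposition, in which the top curve of the block replaces \(e\). We call this a \emph{flip} with \emph{heading} \(u\).

There are two choices of shift modulo the cuff. They decide which boundary cuffs of the four-holed sphere are opposite vertices of the octahedra. A \emph{stretch} at \(e\) is an even number \(\ell\) of consecutive flips in the same four-holed sphere, with the same pairs of opposite cuffs. In a stretch at \(p\) we always take \(k\) opposite to \(k'\). A stretch takes place in a single \(\mathbf H^3_{\R}\). It translates its two pairs of pants by \(\ell u\) in the charts of the four boundary cuffs, and we carry their frames along. The dual graph and the connection are then unchanged, and the offsets change by
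\begin{equation}\label{eq:stretch}
w_e\longmapsto u,\qquad w_{e'}\longmapsto w_{e'}+\ell u\quad\text{for \(e'\) adjacent to \(e\)}.
\end{equation}

A \emph{tower} \(T\) is a finite or infinite sequence of flips. Its group \(\Gamma_T\) is obtained from \(\pi_1S\) by amalgamating with \(\langle e\rangle\times\langle t\rangle\) at each flip. This is the fundamental group of \(S\times\R\) with the flipped curves removed at successive levels. A cusp is \emph{born} as a top curve or in the base, and \emph{dies} when it is flipped. Its group has rank two if it dies, and is cyclic otherwise. Put \(\hG_T=\Gamma_T*\langle c_1,\dots,c_\nu\rangle\), where the second factor is free. Given \(g_1,\dots,g_\nu\in L\), we map \(c_i\) to \(r_ig_i\).

\subsection{Good towers and Dehn filling}

The \emph{top planes} of a finite tower are the translates of the planes of its last pants representation. In the hyperboloid model, each point of \(Y\) has a component in \(N(\Pi)\). The \emph{backward cone} of angle \(\alpha\) consists of the points for which this component is zero or within angle \(\alpha\) of \(-e_1\). It is convex.

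Each edge \((1,c_i^{\pm1})\) separates the Cayley graph of \(\hG_T\). Let \(\beta\) be the supremum of the Gromov products at \(o\) of two orbit points on opposite sides of such an edge.

\begin{definition}
A finite tower, together with \(g_1,\dots,g_\nu\), is \emph{good} if:
\begin{enumerate}
\item[(G1)] \(\Gamma_T\) and \(\hG_T\) act faithfully and geometrically finitely, and their parabolic elements are the nontrivial elements of the cusp groups;
\item[(G2)] for some \(\alpha'<\alpha\), the orbit \(\Gamma_To\) lies in the backward cone of angle \(\alpha'\) of every top plane;
\item[(G3)] the distance from \(\Gamma_To\) to the top planes exceeds \(\beta+d_0\).
\end{enumerate}
\end{definition}

Fix a nontrivial \(a_0\in\pi_1S\) that is not conjugate into a cuff group. Call \((\rho,g_i)\) \emph{admissible} if:
\begin{itemize}
\item \(\rho\) is a pants representation for some decomposition of \(S\) with the graph and connection above;
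\item the empty tower is good;
\item \(\rho(a_0)\) is loxodromic with attracting point \(\xi_*\).
\end{itemize}

\begin{lemma}\label{lem:seed}
Admissible data exist.
\end{lemma}

\begin{proof}
Take all offsets equal to \(\ell e_1\), in the frame of one side, with \(\ell\) large. For a single pants group, the regions at distance more than \(2\) from its line, in the charts of its various cusps, are disjoint. By the combination theorem along cusps \cite{Maskit,BC}, \(\rho\) is faithful and geometrically finite, with only the prescribed parabolics. Moreover, in the chart of a cuff, everything attached beyond one of the two planes lies within distance \(2\) of its line. Let \(\zeta\) be an ideal point midway between the two lines. Then \(\zeta\) is in the domain of discontinuity, and the orbit of any point near \(\zeta\) satisfies (G2).

Choose strongly contracting \(g_i\) with generic fixed points, so that the \(c_i\) play ping-pong on closed subsets of \(\overline X\) missing \(o\) and \(\xi_*\). Conjugate \(\rho\) so that \(\rho(a_0)\) attracts to \(\xi_*\), and then by a large dilation fixing \(\zeta\) and \(\xi_*\). Each nontrivial element of \(\rho(\pi_1S)\) now maps the complement of a small neighborhood of \(\xi_*\) into that neighborhood. Ping-pong gives (G1) and a bound on \(\beta\) independent of the dilation. The distance in (G3) tends to infinity with the dilation.
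\end{proof}

\begin{lemma}\label{lem:fill}
Admissibility is preserved by small changes of the \(g_i\). Suppose that \(T\) is a good tower of stretches over admissible data \((\rho,g_i)\), and that \(\Lambda(\Gamma_T)\) meets an open set \(\mathcal B\subset\partial Y\). Then there are admissible \((\rho',g_i)\), with \(\rho'\) arbitrarily close to \(\rho\), such that \(\Lambda(\rho'(\pi_1S))\) meets \(\mathcal B\).
\end{lemma}

\begin{proof}
We remove the flips one at a time, starting from the first. Let it replace \(e\) by \(q\). In the copy of \(\mathrm{PSL}_2(\mathbb C)\) containing the block group, write \(e(z)=z+2\) and \(t(z)=z+\tau\).

In the representation after the flip, the length of \(w_q\) and the shear at \(q\) form a complex parameter. The element \(e\) is a product of two parabolics on opposite sides of \(q\), so its trace is a nonconstant quadratic function of this parameter. For large even \(j\), a small change of the parameter thus gives \(e\) the multiplier \(\exp\lambda\), where \(\lambda=2\pi i/(j-\tau/2)\). After a conjugation close to the identity,
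\[
e(z)=z\exp\lambda+2,\qquad
e^j(z)=z\exp(\lambda\tau/2)+2\,\frac{\exp(\lambda\tau/2)-1}{\exp\lambda-1}.
\]
As \(j\to\infty\), we get \(e^j\to t\), and \(\langle e\rangle\) converges to \(\langle e,t\rangle\) in the Chabauty topology \cite{JM}. The factor \(\iota\) makes this true in \(L\).

Rebuild the later flips over the perturbed representation, and set \(t=e^j\). Conjugate slightly to restore the attracting point of \(a_0\). This deforms \(\hG_T\) as in Theorem~\ref{thm:W}, and does not change the final connection. The quotient by \(t=e^j\) is the torsion-free group of the shorter tower. Its base surface group is the old one, with the marking changed by \(j\) Dehn twists.

We check that the shorter tower is good for large \(j\). The same check applies to small changes of the \(g_i\). Theorem~\ref{thm:W} gives (G1) and keeps a limit point in \(\mathcal B\). By Chabauty convergence to a discrete group, the elements moving \(o\) a bounded distance are the deformations of a fixed finite set. Orbits stay near the convex hulls of the limit sets, so the closures of the orbits converge in \(\overline X\).

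For (G3), color each deformed orbit point by the side of the edge \((1,c_i^{\pm1})\) to which it is close in \(\overline X\). Every other edge of the deformed Cayley graph joins points of equal color. Inside a large ball this follows from the preceding paragraph, and outside it the edges are small in \(\overline X\). So the colors are the two sides, and the deformed value of \(\beta\) is at most \(\beta+o(1)\). Orbit points are uniformly thick, so they stay away from the deep cusps of the top planes. Hence (G3) persists.

For (G2), consider the chart at a cusp of a top plane. Orbit points have bounded height there, so Cayley edges have bounded Euclidean length. The original orbit lies within bounded distance of the line of the plane. If the deformed orbits did not do so uniformly, they would meet a fixed shell beyond that distance. The shell is compact modulo the cuff, which contradicts convergence. Thus, modulo the pants group, all orbits lie in one compact subset of \(\overline Y\setminus\overline\Pi\), and (G2) persists.
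\end{proof}

\subsection{Bending estimates}

Let \(T\) be a tower over admissible data, and let \(C\subset Y\) be the closed convex hull of \(\rho(\pi_1S)o\). Cutting the drilled \(S\times\R\) along the pairs of pants splits \(\Gamma_T\) as a graph of groups. Glue copies of \(C\) and of the universal covers of the blocks along the planes, following the Bass--Serre tree. The result \(Z_T\) is a proper \(\mathrm{CAT}(-1)\) space \cite[II.11]{BH}. It has an equivariant map \(f\colon Z_T\to Y\) that is isometric on each piece.

Join copies of \(Z_T\) by edges from \(go\) to \(gc_io\). This gives a space \(\hZ_T\), and \(f\) extends to a \(\hG_T\)-equivariant map \(\hZ_T\to X\).

In the chart at a cusp \(y\), the successive planes through \(y\) stand over parallel lines, which are points of \(\R^3\). Joining them in order gives a polygonal curve, the \emph{trail} of \(y\). Each block contributes a unit step along its heading, and the base contributes its offset. If \(y\) dies, the trail is periodic under \(t\). The \emph{section} of \(y\) is the subset of \(\partial Y\) over which the pieces at \(y\) stand. It is \(\R\times(\text{trail})\), thickened by a bounded amount at each copy of the base.

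Given \(\theta>0\), call \(T\) \emph{mild} if the headings below and above each plane differ by at most \(\theta/2\). Here the base has heading \(e_1\). Call an arc of a trail \emph{straight} if its directions differ pairwise by at most \(\theta/2\). A mild tower all of whose trails are straight is a \emph{straight tower}.

Horoballs have height \(10\) from now on. In \(Z_T\) they are disjoint, and the horoball at \(y\) meets only planes through \(y\). For \(C\), this follows from \(h\leq4\), since each point of a plane is within distance \(1\) of one of its height-two horoballs.

\begin{lemma}\label{lem:bend}
For every \(\epsilon>0\) there are \(\theta\) and \(d_0\) such that the following holds when \(\alpha\leq\theta/100\). Let \(T\) be mild, and consider a geodesic of \(\hZ_T\) that crosses only a straight arc of the trail in each horoball. Then its image is a quasi-geodesic, with constants depending only on the admissible data. If the geodesic lies in \(Z_T\), its image is a \((1+\epsilon,\epsilon)\)-quasi-geodesic within \(\epsilon\) of a geodesic of \(Y\).
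\end{lemma}

\begin{proof}
Suppose first that the geodesic lies in \(Z_T\). When it crosses a plane, the tangential part of its velocity and the length of the normal part are preserved. By mildness and (G2), its image turns by at most \(\theta\).

Take a subsegment of length \(10\). If it is not contained in a horoball, it stays at bounded height. Its passages through blocks then have length bounded below, so it crosses boundedly many planes. If it is contained in a horoball, unfolding its horizontal projection makes it a geodesic of \(\mathbf H^3_{\R}\). Folding back changes horizontal distances by a factor of at least \(\cos\theta\).

In both cases the ends of the image are at distance \(10-O(\theta)\). Points spaced \(5\) apart on the image therefore span a broken geodesic with angles close to \(\pi\). Such a broken geodesic is close to a geodesic, which proves the second assertion.

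Let \(\hZ_\emptyset\) be the space of the empty tower. By Lemma~\ref{lem:Q}, discreteness and \(\beta<\infty\), it is quasi-isometrically embedded in \(X\). Replace each passage through a copy of \(\hZ_\emptyset\) that uses an edge by a geodesic of \(X\). This geodesic passes within \(\beta+O(1)\) of the first and last edges used. By (G3), it is long, and at an end lying on a plane it almost coincides with the original path. The local estimate thus holds for the modified path, which proves the first assertion.
\end{proof}

Fix \(\epsilon=10^{-4}\), the corresponding \(\theta<10^{-2}\) and \(d_0\), and \(\alpha=\theta/100\). Take \(\theta_0\) sufficiently small in terms of \(\alpha\). For straight towers, the maps \(f\) are uniform quasi-isometric embeddings, and we have two further estimates.
\begin{enumerate}
\item[(S1)] In each chart, \(\Lambda(\Gamma_T)\) lies within \(10\epsilon\) of the section.
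\item[(S2)] Suppose that the geodesic of \(Z_T\) between two cusp points begins and ends in blocks. Then \(h\leq0.26\), unless they are vertices of a common octahedron.
\end{enumerate}
For (S1), a ray issuing from the cusp remains vertical at least down to height \(6\). For (S2), the geodesic is vertical down to height \(1/2\) at both ends, and these two parts do not overlap. So it has length at least \(\log4\) between the height-one horoballs.

\subsection{Changing the heading}

By \eqref{eq:stretch}, a very long stretch gives the adjacent offsets almost its own direction. So, if we stretch the cuffs along an edge path of the dual graph, with rapidly increasing lengths, the heading is transported by the connection with arbitrarily small error.

A \emph{round} on a connected subgraph is such a sequence along a closed path that begins and ends with \(E_1E_2\) and covers the subgraph. We require that it cross \(E_3E_5\) and \(E_3E_6\) only to return at once. With summable errors, all headings in a succession of rounds stay within \(2\theta_0\) of the first one.

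\begin{lemma}\label{lem:turn}
Let \(v\) be the direction of \(w_{E_1E_2}\), and let \(v'\) be a nearby unit vector. There is a sequence of stretches at the cuffs \(E_iE_j\), using each of them, after which \(w_{E_1E_2},w_a,w_b\) have directions arbitrarily close to \(v'\). All its headings lie within \(\alpha\) of the arc from \(v\) to \(v'\).
\end{lemma}

\begin{proof}
Consider limits of words in \(\omega_1,\omega_2\) all of whose partial products are within \(O(\theta_0)\) of the identity. The commutators \(\omega_{i+1}=[\omega_i,\omega_{i-1}]\) are such words. They are nontrivial and tend to the identity, so their powers yield a short arc of a one-parameter subgroup.

The conjugates of this subgroup by words of length at most two have axes spanning \(\R^3\). Hence the limits include a neighborhood of the identity. Write the rotation along the arc from \(v\) to \(v'\) as a product of many elements of this neighborhood. Perform a round on the \(E_i\), then the edge path that approximates this product, and finally a very long stretch at \(E_1E_2\).
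\end{proof}

\section{Proof of Proposition~\ref{prop:construction}}\label{sec:construction}

Fix admissible data and a nonempty open set \(\mathcal B\subset\partial Y\). After a small change of the \(g_i\), we shall build a good tower whose limit set meets \(\mathcal B\).

\subsection{An arc to the target}

Blocks are symmetric under reflection in their white faces, so our chain will come with a mirror image. We begin with the change of the \(g_i\) needed to keep the two apart.

\begin{lemma}\label{lem:generic}
For generic \(g_1,\dots,g_\nu\) the following holds. Let \(T\) be a straight tower, \(\sigma\) the reflection of \(Y\) in a white face, and \(g\in\hG_T\setminus\Gamma_T\). Then the fixed points of \(g\sigma\) in \(\partial Y\) lie in a round \(2\)-sphere.
\end{lemma}

\begin{proof}
Only countably many pairs \((g,\sigma)\) occur, so fix one and extend \(\sigma\) to \(X\). If the conclusion fails, \(g\sigma\) fixes a hyperplane of \(Y\) pointwise. The kernel of \(\operatorname{Ad}(g\sigma)-1\) on \(\mathfrak{so}(5,1)\) then has dimension at least \(10\). This is an analytic condition on \((g_i)\in L^\nu\), so it suffices to violate it once.

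Let each \(g_i\) be strongly contracting, with generic fixed points \(\zeta_i^\pm\). Then \(c_i\) contracts the complement of \(\zeta_i^-\) towards \(r_i\zeta_i^+\). The point \(\pr(r_i\zeta_i^+)\) is a generic point of a \(U\)-orbit, and no nontrivial isometry of \(Y\) fixes such an orbit pointwise. As a cyclic word, \(g\sigma\) is reduced, because the syllable containing \(\sigma\) reverses the orientation of \(Y\). Ping-pong makes \(g\sigma\) loxodromic, and its fixed points have distinct projections. Its centralizer in \(L\) fixes two points of \(\overline Y\), and so has dimension at most \(7\).
\end{proof}

Assume from now on that the \(g_i\) are generic.

\begin{lemma}\label{lem:arc}
There is an infinite straight tower \(T_0\) in which \(k\) is never flipped, \(k'\) is flipped finitely often, and all other interior cuffs are flipped infinitely often. Write \(\Gamma_0\) and \(\hG_0\) for its groups and \(\hL\) for the limit set of \(\hG_0\). We can choose \(T_0\), an octahedron \(O_0\) in a stretch at \(p\) after the last flip of \(k'\), and a smooth embedded arc \(\gamma\subset\partial Y\), with the properties below.

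Let \(y_0,y_1\) be the vertices of \(O_0\) of types \(k,k'\), and let \(\sigma\) be the reflection in a white face at \(y_0\). Let \(V\subset\overline Y\) be the set of points at distance at least \(0.65\) from the section in the chart at \(y_1\). Put \(V(gy_1)=g(\partial X\cap\pr^{-1}V)\) for \(g\in\hG_0\).
\begin{enumerate}
\item In the chart at \(y_0\) with \(y_1=0\), the arc begins with the segment from \(0.75\mathbf n\) to \(10\mathbf n\), where \(\mathbf n\) is a unit normal to the boundary plane of the stretch. Afterwards it stays outside the ball of radius \(9\). It ends in \(\Gamma_0\mathcal B\cup\sigma\Gamma_0\mathcal B\).
\item The arcs \(g\gamma\) and \(g\sigma\gamma\), for \(g\in\hG_0\), are pairwise disjoint and miss \(\hL\).
\item The sets \(V(y)\) are pairwise disjoint and miss \(\hL\). Only \(V(y_1)\) meets a small neighborhood of \(\gamma\), and only \(V(\sigma y_1)\) meets one of \(\sigma\gamma\).
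\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A preliminary tower.}
Let \(T_1\) consist of infinitely many rounds on all interior cuffs except \(k\) and \(s\), with a stretch at \(s\) after each round. All headings are within \(2\alpha\) of \(e_1\), so \(T_1\) is straight. The limit set \(\hL_1\) of \(\hG_{T_1}\) is homeomorphic to \(\partial\hZ_{T_1}\).

The boundary of each piece has topological dimension at most one. For blocks, it is a nowhere dense subset of \(\mathbb S^2\). For \(C\), it is homeomorphic to such a subset by Tukia's theorem \cite{Tukia}, applied to a geometrically finite representation of \(\pi_1S\) in \(\mathrm{PSL}_2(\mathbb C)\) with the same parabolics. The remaining boundary points form a zero-dimensional set, since the sides of planes and edges give a basis of clopen subsets of it. The sum and addition theorems give \(\dim\hL_1\leq2\). Recall that a closed set of dimension at most two does not separate \(\mathbb S^4\) \cite{HW}.

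\emph{Separation between copies of \(Y\).}
For a straight tower \(T\), call a subset of \(\partial X\) \emph{\(\kappa\)-close} if it lies within visual distance \(\kappa\) of \(\Lambda(\Gamma_T)\) as seen from every point of \(\Gamma_To\). A geodesic from \(\Lambda(\Gamma_T)\) to any other limit point of \(\hG_T\) passes uniformly near each edge that separates them. This has three consequences, for a fixed small \(\kappa\).
\begin{itemize}
\item A \(\kappa\)-close set misses \(\Lambda(\hG_T)\setminus\Lambda(\Gamma_T)\).
\item It misses the translates of \(\kappa\)-close sets by elements of \(\hG_T\setminus\Gamma_T\).
\item As \(\kappa'\to0\), all \(\hG_T\)-translates of \(\kappa'\)-close sets lie in arbitrarily small neighborhoods of \(\Lambda(\hG_T)\).
\end{itemize}

Work in the chart at a cusp point \(y_0\) of \(k\). The white faces at \(y_0\) on the side of \(P\) lie in fixed parallel walls one unit apart. Let \(\sigma\) be the reflection in one wall, and consider an adjacent open slab between walls. For all towers considered here, the section lies in a fixed set \(\R\times\Sigma\), where \(\Sigma\) is a bounded neighborhood of a narrow double cone. Orbit points have uniformly bounded height. So for a large \(R_1>10\), the set \(\mathcal L\subset\partial Y\) of points at distance at least \(R_1\) from \(\R\times\Sigma\) is \(\kappa\)-close. Its intersection with the slab is connected. By \eqref{eq:inv}, (S1) and \(h\leq4\), only powers of \(k\) map a point of \(\mathcal L\) into \(\mathcal L\).

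\emph{The far part of the arc.}
Join a point \(\xi_0\in\mathcal L\) of the slab to \(\mathcal B\) by a path in \(\partial Y\) that avoids
\[
\Lambda^*=(\hL_1\cap\partial Y)\cup\sigma(\hL_1\cap\partial Y).
\]
Consider the hyperplane reflections in the coset \(\Gamma_{T_1}\sigma\). Their mirrors miss \(\xi_0\) and are locally finite off \(\Lambda^*\). Such a reflection satisfies \(g\sigma=\sigma g^{-1}\). It therefore permutes these mirrors, and preserves \(\Lambda^*\) and \(\Gamma_{T_1}\mathcal B\cup\sigma\Gamma_{T_1}\mathcal B\).

Put the path in general position. Reflect its remainder at the first crossing and push it off that mirror. This removes one crossing. By induction we obtain a path \(\gamma_0\) from \(\xi_0\) to \(\Gamma_{T_1}\mathcal B\cup\sigma\Gamma_{T_1}\mathcal B\) that avoids \(\Lambda^*\) and all the mirrors.

\emph{The tower \(T_0\).}
Follow \(T_1\) through a very late and very long stretch at \(p\). Take \(O_0\) in the middle of this stretch, over the slab. Continue with rounds that also omit \(k'\) and \(s'\), stretching \(s\) and \(s'\) separately. If the stretch is late enough, then \(\hZ_{T_0}\) and \(\hZ_{T_1}\) agree on an arbitrarily large ball about \(o\). So \(\gamma_0\cup\sigma\gamma_0\) stays a definite distance from \(\hL\). An element carrying a point of \(\sigma\gamma_0\) into \(\gamma_0\) then moves \(o\) a bounded amount, and belongs to both towers. Thus no new mirror meets \(\gamma_0\).

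The cusp \(y_1\) is born late, so in its chart all points of \(\Gamma_0o\) have very small height and lie near the section. Hence \(V(y_1)\) is \(\kappa'\)-close, with \(\kappa'\) as small as we wish. In particular all \(V(y)\) stay away from \(\gamma_0\cup\sigma\gamma_0\), and by (S1) they miss \(\hL\). Suppose that \(V(y)\) meets \(V(y')\) for distinct \(y,y'\in\Gamma_0y_1\). Then \eqref{eq:inv} and (S1) give \(h(y,y')\geq0.64^2\). This contradicts (S2), as no octahedron has two vertices in \(\Gamma_0y_1\).

\emph{The near part of the arc.}
Let \(\gamma_1\) run from \(0.75\mathbf n\) along the ray \(\R_+\mathbf n\) into \(\mathcal L\), and then inside \(\mathcal L\) and the slab to \(\xi_0\). Orbit points near this ray have very small height, so \(\gamma_1\cup\sigma\gamma_1\) is \(\kappa\)-close.

For \(y\in\Gamma_0y_1\), the set \(V(y)\cap\partial Y\) lies within \(h(y_0,y)/0.64<7\) of \(y\). It can therefore meet \(\gamma_1\) only on the ray, and only if \(y\) lies over the stretch. If \(y\) is opposite to \(y_0\) in an octahedron, this radius is less than \(0.8\), while \(y\) is at distance at least \(1\) from the ray unless \(y=y_1\). Otherwise the radius is less than \(0.41\) by (S2), while the distance is at least \(0.74\). The same holds for \(\sigma\gamma_1\). This proves (3).

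Similarly, suppose that \(g\in\Gamma_0\setminus\langle k\rangle\) identifies two points of \(\gamma_1\cup\sigma\gamma_1\). By \eqref{eq:inv} and \(h\leq4\), both \(gy_0\) and \(g^{-1}y_0\) lie over the stretch, and \(h(y_0,gy_0)\geq0.74^2\). This contradicts (S2). So the translates of \(\gamma_1\) and \(\sigma\gamma_1\) are pairwise disjoint.

Finally put \(\gamma=\gamma_1\cup\gamma_0\). Only finitely many elements of \(\hG_0\) can violate (2). The nontrivial ones have no fixed points off \(\hL\). By Lemma~\ref{lem:generic} and the avoidance of mirrors, the fixed sets of the maps \(g\sigma\) have codimension at least two in \(\partial Y\) near \(\gamma\). A general-position perturbation away from the initial segment now gives (2).
\end{proof}

\subsection{A chain of octahedra}

We define points \(y_2,\dots,y_{m+1}\) in the chart at \(y_0\). Choose a large integer \(j_0\), and put
\[
y_j=\Bigl(1-\frac1j\Bigr)\frac{\mathbf n}{\sqrt2}\qquad(1\leq j\leq j_0).
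\]
Continue along the ray and then along \(\gamma\), with steps of constant length \(1/(\sqrt2j_0^2)\), until the end of \(\gamma\). For large \(j_0\), the point \(y_m\) lies in \(\Gamma_0\mathcal B\cup\sigma\Gamma_0\mathcal B\).

Give \(y_j\) the chart for which \(h(y_0,y_j)=1/(2\min(j,j_0)^2)\). Then \(h(y_j,y_{j+1})=1/2\) for all \(j\). Place \(y_{j-1}\) at the origin of the chart at \(y_j\), and let \(z_j\) be the position of \(y_{j+1}\). We take the changes of chart to be the inversions
\begin{equation}\label{eq:change}
\xi\longmapsto\frac{\xi-z_j}{2|\xi-z_j|^2}.
\end{equation}

For comparison, the \emph{standard chain} consists of the integer points of a line, with equal horoballs. It has \(|z_j|=\sqrt2\) and \(z_{j+1}=-z_j\). Our chain is M\"obius equivalent to it for \(j\leq j_0\). Since \(\gamma\) is smooth, any bounded number of consecutive terms of our chain converges to the standard chain as \(j_0\to\infty\), uniformly in \(j\) and up to M\"obius transformations.

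Let \(x_0,x_1\) be the unit cuff directions of \(O_0\) at \(y_0,y_1\). They are orthogonal to each other and to \(z_1=\sqrt2\,\mathbf n\). Choose unit vectors in \(\R^4\) recursively so that
\[
x_{j+1}\perp x_j,\ x_{j-1},\ z_{j+1},
\]
where \(z_{m+1}=-z_m\). Let \(O_j\) be the regular ideal octahedron that stands, in the chart at \(y_j\), over the unit square with center \(z_j\) and sides \(x_j,x_{j+1}\). Take its faces at \(y_j\) perpendicular to \(x_j\) to be white. By \eqref{eq:change}, its white faces at \(y_{j+1}\) are perpendicular to \(x_{j+1}\).

Let \(Y_j\) be the copy of \(\mathbf H^3_{\R}\) containing \(O_j\). In the chart at \(y_j\),
\begin{equation}\label{eq:skew}
\partial Y_{j-1}=\R x_j+\R x_{j-1},\qquad \partial Y_j=z_j+\R x_j+\R x_{j+1}.
\end{equation}
Modulo the cuff direction \(x_j\), these are perpendicular skew lines at distance close to \(\sqrt2\). Since \(z_j\perp x_j\), the white faces of \(O_{j-1}\) and \(O_j\) at \(y_j\) lie in the same two walls. Let \(\Delta_j\) be the group generated by the reflections in these walls.

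For \(1\leq j\leq m\), define two subsets of \(\overline Y\).
\begin{itemize}
\item \(W_j\) is the closed \(0.6\)-neighborhood of \(\partial Y_j\) in the chart at \(y_j\), together with \(y_j\). It is compact and \(\Delta_j\)-invariant.
\item \(Q_j\) is the open set of points whose projection to \(Y_j\) is interior to \(O_j\).
\end{itemize}
In a chart at a cusp of \(Y_j\), the height of this projection equals the distance from the point to \(\partial Y_j\).

\begin{lemma}\label{lem:chain}
For large \(j_0\), we have \(W_l\subset Q_j\) whenever \(l\geq j+2\). Moreover, each \(W_l\setminus\{y_1\}\) lies in the union of the interior of \(V\) and a prescribed neighborhood of \(\gamma\).
\end{lemma}

\begin{proof}
For the standard chain, let \(\chi\) be the coordinate along the line, so that \(\chi(y_j)=j\). Then \(Q_j\) is the exterior of eight balls of radius \(1/\sqrt2\). They are centered at the vertices of a unit cube having \(y_j,y_{j+1}\) as opposite face centers. So \(Q_j\) contains \(\infty\) and every point with \(\chi\notin[j-0.71,\,j+1.71]\).

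In the chart at \(y_l\), the hyperplane \(\chi=l\) is the bisector of \(y_{l-1}\) and \(y_{l+1}\). Since \(\sqrt2-0.6>1/\sqrt2\), the set \(W_l\) is bounded and lies in \(\chi\geq l\). This gives the first assertion for the standard chain, and hence for ours when \(l-j\) is bounded.

Now let \(l-j\) and \(j_0\) tend to infinity. If \(j\) stays bounded, then \(W_l\) shrinks to a point of the ray beyond \(\mathbf n/\sqrt2\), or of \(\gamma\). In the standard coordinates this point is \(\infty\) or has \(\chi<0.1\), so it lies in \(Q_j\). If \(j\to\infty\), work in the chart at \(y_0\). The diameters of \(W_l\) and of the complement of \(Q_j\) are \(O(|y_j-y_{j+1}|)\), while \(|y_l-y_j|/|y_j-y_{j+1}|\to\infty\) because the arc is embedded. This proves the first assertion.

For bounded \(l\), the description above shows that \(W_l\) is at distance at least \(1/\sqrt2\) from \(\partial Y_0\) in the chart at \(y_1\). The section coincides with \(\partial Y_0\) far around the origin and is straight, so \(W_l\setminus\{y_1\}\) is interior to \(V\). For large \(l\), the set \(W_l\) is small and lies near the ray or near \(\gamma\). The part of the ray before \(\gamma\) is interior to \(V\), since \(0.5/0.75>0.65\).
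\end{proof}

Fix such a \(j_0\).

\subsection{Ping-pong along the chain}

For \(j\geq1\), regard \(Y_j\), tiled by copies of \(O_j\), as the universal cover of a bi-infinite stretch at \(p\), with \(y_j,y_{j+1}\) of types \(k,k'\) in alternating order. Let \(\Gamma_j<L\) be its group. Each octahedron has exactly one vertex in \(\Gamma_jy_j\), and the opposite vertex is in \(\Gamma_jy_{j+1}\). Amalgamate along the cyclic stabilizers of \(y_1,\dots,y_m\) to form
\[
\hG_0*_{\mathbb Z}\Gamma_1*_{\mathbb Z}\cdots*_{\mathbb Z}\Gamma_m .
\]
The vertices of its Bass--Serre tree carry translates of \(\hZ_{T_0}\) and of the \(Y_j\). We call these \emph{sheets}. They are uniformly quasi-isometrically embedded in \(X\). We call the edges \emph{necks}. Each neck has a cusp point and a chart in a translate of \(Y\).

\begin{lemma}\label{lem:pingpong}
There is \(\kappa>0\) with the following property. At each neck, take limit points of two sheets on opposite sides, other than the cusp point of the neck. Then their projections are at distance at least \(\kappa\) in the chart. Moreover, there is an equivariant family of nonempty, pairwise disjoint open subsets of \(\partial X\) indexed by the necks.
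\end{lemma}

\begin{proof}
We define subsets \(A_j\subset B_j\) of the chart at \(y_j\) by descending induction. Put \(A_m=W_m\). Let \(B_j\) be the open \(\kappa_j\)-neighborhood of \(A_j\), with \(\kappa_j\) small, and put
\[
A_j=W_j\cup\Gamma_j\overline{B_{j+1}}\qquad(1\leq j<m).
\]
We claim that \(A_j\subset W_j\cup\Delta_j\mathcal N_j\), where \(\mathcal N_j\) is an arbitrarily small neighborhood of \(\bigcup_{l>j}W_l\).

Assume this for \(j+1\). Let \(\xi\in g\overline{B_{j+1}}\) lie outside \(W_j\), where \(g\in\Gamma_j\). Its projection to \(Y_j\) has height above \(0.6\) at \(y_j\), so it lies in an octahedron \(O\) at \(y_j\).

Suppose first that \(\xi\) is near \(g\Delta_{j+1}W_l\) with \(l\geq j+2\). By Lemma~\ref{lem:chain}, \(O\in g\Delta_{j+1}O_j\). Otherwise \(\xi\) is near \(gW_{j+1}\). By \eqref{eq:skew}, its projection has height above \(0.8\) at \(y=gy_{j+1}\). So \(y\) is the vertex of \(O\) opposite to \(y_j\), and \eqref{eq:inv} gives \(|\xi-y_j|_y<5/6\). In the chart at \(y\), the point \(y_j\) is thus within \(1.44\) of \(g\partial Y_{j+1}\). The centers of the squares outside the row of \(gO_j\) are at distance more than \(1.7\) from that plane. So again \(O\in g\Delta_{j+1}O_j\).

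In both cases \(O\) belongs to the same block as \(O_j\), so \(O\in\Delta_jO_j\). The group generated by the white reflections of a block acts freely on its octahedra. Hence \(g\in\Delta_j\Delta_{j+1}\), and \(\xi\in\Delta_j\mathcal N_j\). This proves the claim.

To the neck at \(y_j\), attach the \emph{far region} \(B_j\) as seen from sheet \(j-1\), and the complement of \(A_j\) as seen from sheet \(j\). Pull these back to \(\partial X\) by \(\pr\), and extend equivariantly. We check that the far regions of the necks of one sheet are pairwise disjoint and miss its limit set.

Let \(j\geq1\). The complement of \(A_j\) projects into the interior of the union of the octahedra at \(y_j\). By the claim and Lemma~\ref{lem:chain}, the same holds for \(B_{j+1}\) at \(y_{j+1}\). So distinct far regions of the same type are disjoint. Those of different types are disjoint by the definition of \(A_j\).

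For sheet \(0\), the set \(B_1\) lies in the union of \(V\) and the \(\Delta_1\)-orbit of a small neighborhood of \(\gamma\). The reflections in \(\Delta_1\) belong to \(\Gamma_0\sigma\), so Lemma~\ref{lem:arc} applies.

It follows by nesting along the tree that limit points beyond the neck at \(y_j\) project into \(A_j\), and those before it project outside \(B_j\). The open sets \(\pr^{-1}(B_j\setminus\overline{A_j})\) and their translates are pairwise disjoint for the same reason.
\end{proof}

A \emph{reduced path} follows a path without backtracking in the tree. In each sheet it is the image of a segment of the geodesic joining the cusp points of the two necks, between their horospheres. At each neck it jumps along the geodesic of \(X\) from its point of arrival to its point of departure. In the first and last sheets, it follows any geodesic aimed at the cusp point of the neck.

\begin{lemma}\label{lem:reduced}
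Reduced paths are uniform quasi-geodesics.
\end{lemma}

\begin{proof}
Up to a bounded error, we may extend the path to limit points of its first and last sheets. List these two points and the cusp points of the necks in order. Consider a neck with cusp point \(y\), arrival point \(x\) and departure point \(x'\). Let \(\xi\) be an earlier point of the list and \(\xi'\) a later one.

The point \(y^-\) immediately before \(y\) projects within bounded distance of \(x\) in the chart, because sheets are quasi-isometrically embedded. By Lemma~\ref{lem:pingpong} and the uniform continuity of \(\pr\), the points \(y^-\) and \(\xi'\) are visually separated at \(x\). So the geodesic from \(y^-\) to \(\xi'\) follows the path as far as \(x\).

Applied at the next neck, this shows that \(\pr(\xi')\) is within bounded distance of \(x'\) in the chart at \(y\). Symmetrically, \(\pr(\xi)\) is within bounded distance of \(x\). By Lemma~\ref{lem:pingpong} again, \(\xi\) and \(\xi'\) are visually separated at both \(x\) and \(x'\).

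Every earlier point of the path lies near a ray from \(x\) to some such \(\xi\), and every later point lies near a ray to some such \(\xi'\). The same holds at \(x'\). This bounds the Gromov products at the break points.

By \eqref{eq:skew}, a jump of bounded length is at bounded distance from the crossing of its two sheets. Seen from there, the open set attached to the neck contains a ball of definite size. These sets are disjoint, so a subpath of bounded diameter has boundedly many jumps. The proof of Lemma~\ref{lem:Q} now applies.
\end{proof}

\subsection{Realization of the chain in a tower}

\begin{lemma}\label{lem:realize}
Given \(R\) large and \(\delta>0\), there are \(M>R\) and a finite mild tower \(T\) of stretches with the following properties.
\begin{enumerate}
\item \(\hZ_T\) agrees with \(\hZ_{T_0}\) within distance \(R\) of the center of \(O_0'=O_0\).
\item There are octahedra \(O_1',\dots,O_m'\) in \(Z_T\) such that \(O_{j-1}'\) and \(O_j'\) share a cusp \(K_j\), and \(f(O'_j)\) is \(\delta\)-close to \(O_j\). The ball of radius \(R\) about the center of \(O_j'\) lies in a single stretch at \(p\). We write \(K_{m+1}\) for the cusp opposite to \(K_m\) in \(O'_m\).
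\item All trails are straight, except those of the translates of \(K_1,\dots,K_{m+1}\). These are simple periodic curves whose arcs of length \(M\) are straight.
\item Suppose that two points of the trail of \(K_j\) are at arc distance at least \(M\) and Euclidean distance at most \(R\). Then \(j\leq m\) and, up to a period, they are within arc distance \(3R\) of \(O_{j-1}'\) and \(O_j'\) respectively.
\end{enumerate}
The last heading of \(T\) is within \(\alpha\) of \(e_1\).
\end{lemma}

\begin{proof}
Stretches only translate lines in the chart of a living cusp. Hence (2) amounts to prescribing the heading \(v_j\) of \(O_j'\), and a bounded displacement in \(\R^3\) between \(O_{j-1}'\) and \(O_j'\) in the chart of \(K_j\). Once we fix the parity of the position of each block in its stretch, these data are determined recursively. By \eqref{eq:skew}, \(v_j\perp v_{j-1}\).

\emph{A polygon.}
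We first draw, at a small scale, the path that \(P\) and \(P'\) will follow. Choose times
\[
0=b_1=t_0<b_2<t_1<b_3<\dots<b_{m+1}<t_m<b_{m+2}=b_{m+3}.
\]
The cusp \(K_j\) will live during \([b_j,b_{j+2}]\). Choose a polygonal path \(\phi\) in \(\R^3\), turning by less than \(\alpha\) at each vertex, such that:
\begin{itemize}
\item \(\phi(t_j)=0\), with direction \(v_j\) for \(j\geq1\);
\item \(\phi\) has direction \(e_1\) on \([0,b_2]\) and near each \(b_j\);
\item the chord \(\phi(b_{j+2})-\phi(b_j)\) is within angle \(\alpha/2\) of \(e_1\).
\end{itemize}
To obtain \(\phi\), turn gradually towards \(e_1\) after each visit to \(0\), go very far, and return by a wide loop. By general position in \(\R^3\), we may assume that the periodic extension of each \(\phi|_{[b_j,b_{j+2}]}\) is simple, except for the transverse crossing at the times \(t_{j-1},t_j\) in each period when \(j\leq m\).

\emph{Following the polygon.}
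Follow \(T_0\) long enough to obtain (1), and end with a stretch at \(p\). Then realize the edges of \(\ell\phi\), for a very large \(\ell\), by stretches at \(p\).

At a vertex, \(w_p\) has length at most \(5\) and is within angle \(3\alpha\) of the next direction \(u\). So there is a unit vector \(v\), within \(4\alpha\) of \(u\) and depending continuously on the data, with \(w_p+4v\in\R_+u\). Use Lemma~\ref{lem:turn} to give \(w_a,w_b\) the direction \(v\), and perform stretches of length \(2\) at \(a\) and \(b\). By \eqref{eq:stretch}, the next heading is \(u\), and \(P,P'\) have moved a bounded amount.

At time \(b_{j+2}\), perform a stretch of length \(2\) at the cuff \(k\) or \(k'\) that carries \(K_j\), where \(K_0=y_0\). Its heading is within \(\alpha\) of \(e_1\), by the chord condition. Then \(K_j\) dies and \(K_{j+2}\) is born.

Suppose for the moment that Lemma~\ref{lem:turn} is exact. The deviations from \(\ell\phi\), including rounding to even lengths, are bounded independently of \(\ell\). Before each time \(t_j\), vary the directions of two nonparallel edges by \(O(1/\ell)\). By a degree argument, the resulting positions cover any prescribed bounded set. So we can reach exactly the displacement required for \(O_j'\). Taking the finitely many errors in Lemma~\ref{lem:turn} small enough now gives (2).

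Every cusp other than \(K_1,\dots,K_{m+1}\) either lives through at most two consecutive turns, or sees only headings near \(e_1\). The second case includes \(s,s'\) and the punctures. The directions on each such trail differ by less than \(50\alpha\), as do the headings on the two sides of each plane. Finally, the trail of \(K_j\) is within bounded distance of \(\ell\) times the periodic extension of \(\phi|_{[b_j,b_{j+2}]}\). Near the crossing it consists of two straight arcs placed as in \eqref{eq:skew}. Thus (3) and (4) hold with \(M=\sqrt\ell\), for large \(\ell\).
\end{proof}

\subsection{Discreteness and faithfulness}

Extend \(T\) as follows. Use Lemma~\ref{lem:turn} to bring the direction of \(w_{E_1E_2}\) within \(\theta_0\) of \(e_1\). Then perform many \emph{final rounds} on all interior cuffs. The conclusions of Lemma~\ref{lem:realize} persist.

\begin{lemma}\label{lem:good}
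For suitable \(R\) and \(\delta\), and sufficiently many long final rounds, the tower \(T\) is good and \(\Lambda(\Gamma_T)\) meets \(\mathcal B\).
\end{lemma}

\begin{proof}
The constants of Lemmas~\ref{lem:bend} and~\ref{lem:reduced} do not depend on \(R\) or \(\delta\). Increase them slightly, and let \(R_0\) be the corresponding scale in the local-to-global principle. Choose \(R\gg\exp R_0\), and then \(\delta\) small.

\emph{Condition (G1).}
Take a geodesic of \(\hZ_T\) between orbit points. Suppose that it crosses a trail arc of length at least \(M\) in a horoball at a translate of some \(K_j\). Replace the image of this excursion by the geodesic of \(X\) with the same ends. Call the replacement a \emph{short jump} if its ends are at Euclidean distance at most \(R\) in the chart, and a \emph{long jump} otherwise.

The original excursion is almost vertical near both ends, and so is a long jump. Hence a subpath of length \(R_0\) meeting no short jump is a geodesic, or is close to a path covered by Lemma~\ref{lem:bend}. If it meets a short jump, then Lemma~\ref{lem:realize}(4) places it near a translate of a pair \(O_{j-1}',O_j'\). By (1) and (2) of that lemma, it is close to part of a reduced path, and Lemma~\ref{lem:reduced} applies. The modified path is therefore a uniform quasi-geodesic.

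The finitely many exceptional trails are simple and periodic, so they are bi-Lipschitz to lines. The replacements thus move the path a bounded distance and change its length by a bounded factor. Every geodesic segment of \(\hZ_T\) lies uniformly near a geodesic between orbit points. So \(f\) is a quasi-isometric embedding, with constants independent of the final rounds.

The torsion-free groups \(\Gamma_T\) and \(\hG_T\) act properly on \(Z_T\) and \(\hZ_T\), and cocompactly outside the horoballs. Their images are therefore faithful and geometrically finite, with the same parabolics \cite{Bowditch}.

\emph{Condition (G3).}
The number \(\beta\) is bounded independently of the final rounds. Each final round moves every pair of pants. A path of bounded length from an orbit point crosses boundedly many planes. So the distance from \(\Gamma_To\) to the top planes tends to infinity with the number of rounds.

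\emph{Condition (G2).}
The headings of the final rounds are within \(3\theta_0\) of \(e_1\). Interior cuffs are reborn in each round, and the trails of the punctures are dominated by their last long segments. Thus the section at each cusp of a top plane \(\Pi\) lies in its backward cone of angle \(\alpha/4\).

Join \(\Pi\) to an orbit point by a shortest geodesic of \(Z_T\). It starts at some \(x\in\Pi\), perpendicularly to \(\Pi\). Suppose that \(x\) has height above a large constant \(H\) in a cusp of \(\Pi\). Then the geodesic ends or leaves the horoball at distance at least \(H/2\) along the section. The image of its endpoint is within bounded Euclidean distance of that place. It therefore lies in the cone of angle \(\alpha/2\).

Otherwise, an arbitrarily long initial segment meets only blocks of the final rounds. We chose \(\theta_0\) small in terms of \(\alpha\). So Lemma~\ref{lem:bend}, with a smaller \(\epsilon\), shows that the image of this segment points within \(\alpha/4\) of \(-e_1\). The whole image is a uniform quasi-geodesic, so its endpoint again lies in the cone of angle \(\alpha/2\).

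\emph{The target.}
Any two white reflections of \(O_j\) differ by an element of its block group, and the reflections in \(\Delta_m\) fix \(y_m\). So \(\sigma y_m=gy_m\), where \(g\) is a product of elements of the block groups of \(O_0,\dots,O_{m-1}\). Hence a fixed word in these groups and \(\Gamma_0\) carries \(y_m\) into \(\mathcal B\). For large \(R\) and small \(\delta\), the corresponding element of \(\Gamma_T\) carries the cusp point of \(K_m\) into \(\mathcal B\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Let \(\mathcal B_1,\mathcal B_2,\dots\) be a basis of nonempty open subsets of \(\partial Y\). Start with Lemma~\ref{lem:seed}. By Lemmas~\ref{lem:good} and~\ref{lem:fill}, any admissible data can be approximated by admissible data whose surface group has a limit point in \(\mathcal B_j\). Some element of \(\pi_1S\) is then loxodromic with attracting point in \(\mathcal B_j\), and this is an open condition.

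We obtain nested compact neighborhoods in \(\operatorname{Hom}(\pi_1S,L)\times L^\nu\), with diameters tending to zero, each containing admissible data in its interior. Throughout the \(j\)-th one, \(a_0\) is loxodromic and some loxodromic element attracts to a point of \(\mathcal B_j\).

Take their common point. A limit of discrete faithful representations of a nonabelian free group is discrete and faithful \cite[Lemma~1.1]{GM}. So \(\hG\) is discrete and free of rank \(13+\nu\). The limit set of \(\Gamma=\rho(\pi_1S)\) is closed and dense in \(\partial Y\), and \(\rho(a_0)\) fixes \(\xi_*\).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We need a density statement for horospheres of the kind studied in \cite{Dalbo}. We include a proof in order to cover frames and the spin group.

\begin{lemma}\label{lem:horo}
For \(\Gamma\) as in Proposition~\ref{prop:construction}, the set \(\Gamma U\) is dense in \(L\).
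\end{lemma}

\begin{proof}
Let \(\lambda\in\Gamma\) be loxodromic with attracting point \(\xi_*\). Use coordinates on \(\partial Y\) in which \(\xi_*=0\) and the repelling point is \(\infty\). The stabilizer \(J\) of these two points is the product of \(\R_+\) with \(\mathrm{SO}(4)\) or \(\mathrm{Spin}(4)\). The space \(L/U\) is a principal \(J\)-bundle over \(\partial Y\). Over \(\R^4\) it is \(\R^4\times J\), with the action \(g(z,\mu)=(gz,g'(z)\mu)\), where \(g'(z)\) is the lifted derivative.

Let \(F\) be the closure of \(\Gamma\cdot(0,1)\), and put \(J'=\{\mu:(0,\mu)\in F\}\). Then \(FJ'\subset F\), so \(J'\) is a closed semigroup. It contains the cocompact subgroup \(\langle\lambda\rangle\), and is therefore a group. Cocompactness also shows that \(F\) projects onto a closed invariant set, which must be \(\partial Y\).

If \((z,\mu)\in F\), then \((\lambda^jz,\lambda^j\mu\lambda^{-j})\in F\). A subsequence converges to \((0,\mu)\), so \(\mu\in J'\). Applying this to \((z,\mu)\) and to \(g(z,\mu)\) gives \(g'(z)\in J'\), for every \(g\in\Gamma\) and every \(z\) with \(gz\neq\infty\).

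Take \(g\) not fixing \(\infty\). The quotients \(g'(z_1)^{-1}g'(z_2)\) form a connected set containing the identity. They include all dilations and all products of two reflections, up to lifts. Hence \(J'=J\) and \(F=L/U\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Let \(F\) now be the closure of \(\hG L\) in \(G\). Suppose that \(E\subset F\) and \(LE=E\). Since \(r_i\) commutes with \(U\),
\[
F\supset\Gamma c_iE=\Gamma r_iUE=\Gamma Ur_iE .
\]
Lemma~\ref{lem:horo} gives \(Lr_iE\subset F\). Starting from \(E=L\), we see that \(F\) contains the semigroup generated by \(L\) and the \(r_i\). Thus \(F=G\). The closed invariant set \(\Lambda(\hG)\) contains \(\partial Y=L\xi_*\), so it contains \(F\xi_*=\partial X\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a basis of root vectors for the centralizer of \(U\) in the Lie algebra of \(N\). Let the \(r_i\) be their exponentials and the inverses of these. The semigroup generated by \(L\) and the \(r_i\) is a group. It contains the whole centralizer, because \(L\) contains the dilations. It also contains an element of \(L\) that conjugates \(N\) to the opposite horospherical subgroup. So it equals \(G\) as soon as it contains \(N\).

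In the octonionic case \(U\) is central in \(N\), and we are done. For \(X=\mathbf H^n_{\mathbb F}\), write the Lie algebra of \(N\) as \(\mathbb F^4\oplus\mathbb F^{n-5}\oplus\operatorname{Im}\mathbb F\), with \(U\) corresponding to \(\R^4\subset\mathbb F^4\). The centralizer contains the last two summands. The brackets of \(\operatorname{Im}\mathbb F\) with the opposite root space of \(\mathfrak{so}(5,1)\) span \((\operatorname{Im}\mathbb F)^4\). So the group contains \(N\) in this case too. Propositions~\ref{prop:construction} and~\ref{prop:spread} complete the proof.
\end{proof}

\end{document}
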